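\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\hh}{\mathsf h}
\newcommand{\NN}{\mathsf N}
\def\div{\mathrm{div}\,}
\def\curl{\mathrm{curl}\,}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\na{\nabla}
\def\pa{\partial}
\def\ov{\overline}

\title{On vacuum formation for the viscous Saint-Venant equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

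\begin{abstract}
We consider the compressible Navier-Stokes equation with viscous term
$\div(\rho\na u)$ and pressure $\rho^\gamma$ on the torus $\T^N$,
$N=2$ or $3$, without any force. For every $\gamma\geq1$, we prove
that there are $C^\infty$ initial data with positive density whose
solution reaches vacuum, and blows up, in finite time. The data can be
taken arbitrarily close to the state of rest in the norms given by the
energy and the Bresch-Desjardins entropy. In particular, global
regularity fails for the two-dimensional Saint-Venant model for
shallow water with this viscous term.
\end{abstract}

\section{Introduction}

We study the regularity of solutions of the isentropic compressible
Navier-Stokes equation with a viscosity equal to the density:
\begin{equation}\label{ns}
\begin{array}{l}
\pa_t\rho+\div(\rho u)=0,\\[2pt]
\pa_t(\rho u)+\div(\rho u\otimes u)+\na\rho^\gamma-\div(\rho\na u)=0 .
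\end{array}
\end{equation}
This is the system of Mellet and Vasseur \cite{MV} in its principal
case $h(\rho)=\rho$, $g(\rho)=0$. When $N=2$ and $\gamma=2$ it is the
viscous Saint-Venant model, and $\rho$ is the depth of the water.
Since the viscosity vanishes with $\rho$, most of the theory of
(\ref{ns}) is about coping with vacuum. The question behind it is
whether vacuum appears at all when the data are smooth and the
initial density is positive.

Close to equilibrium, in strong norms, smooth solutions are global
(Kloeden \cite{Kl}, Sundbye \cite{Su}). For large data the basic tool
is the entropy of Bresch and Desjardins \cite{BD}, which bounds
$\na\sqrt\rho$ in $L^2$. Mellet and Vasseur \cite{MV} combined it with
an additional moment of the velocity to prove the stability of weak
solutions. Weak solutions for this class of systems were later
constructed by Vasseur and Yu \cite{VY}, Li and Xin \cite{LX}, and
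Bresch, Vasseur and Yu \cite{BVY}. These results allow vacuum, but do
not say whether it forms.

Under symmetry assumptions it does not. This was shown in dimension
one by Haspot \cite{Ha}, and for radial flows in dimension two by
Huang, Meng and Zhang \cite{HMZ} (see also \cite{CZZ,HM}). Recently
Huang, Lei and Meng \cite{HLM} proved that in a disk all rotationally
symmetric solutions of (\ref{ns}), with arbitrary swirl, are global
for every $\gamma>1$. The singularities in the literature that we know
of concern other viscosity laws, in dimension three. They are
implosions (Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS};
Chen, Liu and Zhu \cite{CLZ}), vacuum on a wall for superlinear
viscosities (Huang and Li \cite{HL}), and vacuum at the center of a
radial flow when the Bresch-Desjardins relation fails \cite{Thr}.

The main obstacle to vacuum formation in (\ref{ns}) is the equation of
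the effective velocity. When $N=2$ it reads
\begin{equation}\label{eff}
\rho(\pa_t+u\cdot\na)(u+\na\log\rho)+\na\rho^\gamma=\na^\perp(\rho\,\curl u).
\end{equation}
In the symmetric situations above, the right hand side has no
component along $\na\rho$, and this leads to a bound on $\na\log\rho$.

Our main contribution is to show that, without symmetry, smooth
solutions of (\ref{ns}) do reach vacuum in finite time. The
singularity is a self-similar vortex. It collapses much faster than
the parabolic scale, so that inertia and pressure are negligible in
its core. The vortex rotates rapidly and carries a small wave of high
angular frequency. On average, this wave gives the right hand side of
(\ref{eff}) a positive component along $\na\rho$. The rotation and the
wave are driven by the surrounding fluid, which is smooth in time. No
force is needed provided that two ratios of exponents of the profile
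are rational, and we achieve this by adjusting two parameters.

Several tools are borrowed. We use Mellin analysis at a singular point
as in Kondrat'ev \cite{Ko}. As in \cite{MRRS}, high derivatives are
damped by an outgoing flow and finitely many unstable directions are
removed by the choice of the data. The averaging is in the spirit of
the theory of wave-induced mean flows \cite{AM}.

\vspace{5pt}

The result is stated in the next section. Section \ref{sec:prof}
contains the self-similar form of (\ref{eff}) and the statement on the
existence of a profile. Theorem \ref{thm} is deduced from it in
Section \ref{sec:proof}, and the profile is constructed in Section
\ref{sec:constr}.

\section{Notations and main result}

We write $A\lesssim B$ for $A\leq CB$, and $A\asymp B$ when
$A\lesssim B\lesssim A$. In the plane, $q^\perp=(-q_2,q_1)$ and
$\curl q=\pa_1q_2-\pa_2q_1$. The letter $\chi$ denotes a smooth even
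function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For
$x\in\T^N$, $|x'|$ is the distance from $(x_1,x_2)$ to the origin of
$\T^2$.

\vspace{10pt}
\noindent{\bf Notion of solution}

A smooth solution on $[0,T^*)$ is a solution of (\ref{ns}) in
$C^\infty([0,T^*)\times\T^N)$ with $\rho>0$. It is classical that
smooth data $(\rho_o,u_o)$ with $\rho_o>0$ generate a unique maximal
smooth solution.

\vspace{10pt}
\noindent{\bf Main result}

\begin{thm}\label{thm}
Let $N\in\{2,3\}$, $\gamma\geq1$, $1\leq p<\infty$ and $\eta>0$. There
exist $a>4$, an integer $\nu$, a time $T^*<\infty$ and a smooth
solution of (\ref{ns}) on $[0,T^*)$, with data satisfying
\begin{equation}\label{small}
0<\rho_o\leq2,\qquad \|\sqrt{\rho_o}-1\|_{H^1}+\|u_o\|_{W^{1,p}}\leq\eta,
\end{equation}
such that, on $[0,T^*)\times\T^N$,
\begin{equation}\label{rate}
\rho(t,x)\asymp\big(|x'|+(T^*-t)^\nu\big)^a .
\end{equation}
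Moreover $u$ and $\sqrt\rho$ stay bounded in $W^{1,p}$, while
$$
\|\na u(t)\|_{L^\infty}\asymp(T^*-t)^{-1},\qquad
\|\na\log\rho(t)\|_{L^\infty}\asymp(T^*-t)^{-\nu}.
$$
\end{thm}

\begin{remark}
For $p>N$, (\ref{small}) makes the energy, the Bresch-Desjardins
entropy and the moment $\int\rho|u|^{2+\delta}$ of \cite{MV} as close
as we wish to their values at rest. So no smallness condition on these
quantities prevents vacuum.
\end{remark}

\begin{remark}
For $N=3$ we take a solution independent of $x_3$, with $u_3=0$. From
now on $N=2$.
\end{remark}

\begin{remark}
The viscous term is the one used in the proofs of \cite{MV}. The
theorem does not cover the symmetric stress $\div(\rho D(u))$, and we
do not claim that the singularity is stable.
\end{remark}

\section{Effective velocity and self-similar profiles}\label{sec:prof}

With $\sigma=\log\rho$, system (\ref{ns}) reads $\cF(\sigma,u)=0$, where
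$$
\cF(\sigma,u)=\left(\begin{array}{c}
\pa_t\sigma+u\cdot\na\sigma+\div u\\[2pt]
\pa_tu+u\cdot\na u+\gamma e^{(\gamma-1)\sigma}\na\sigma-\Delta u-\na\sigma\cdot\na u
\end{array}\right).
$$
We call {\it reduced system} the one obtained by dropping the first
three terms of the second line. For $t<0$ and any $\nu>0$, the pair
\begin{equation}\label{ss}
\sigma^*=\nu a\log|t|+\Sigma(y),\qquad u^*=\nu|t|^{\nu-1}U(y),\qquad y=x/|t|^\nu,
\end{equation}
solves the reduced system as soon as
\begin{equation}\label{prof}
\Delta U+\na\Sigma\cdot\na U=0,\qquad (y+U)\cdot\na\Sigma+\div U=a .
\end{equation}
The following lemma is the form taken by (\ref{eff}).

\begin{lemma}\label{lem:bd}
Let $U,q$ be plane vector fields, $a$ a function and $\eps$ a
constant. Set $\cV=\eps^2y+U$ and $\omega=\curl U$, and denote
$\cV\cdot\na$ by a dot. If
$$
\Delta U+q\cdot\na U=0,\qquad \cV\cdot q+\div U=\eps^2a,
$$
then
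\begin{equation}\label{bd}
\dot q+\eps^2q-\omega q^\perp-\na^\perp\omega-\eps^2\na a=(\curl q)\,\cV^\perp .
\end{equation}
In particular, for a solution of (\ref{prof}) with $a$ constant,
$\Phi=\Delta\Sigma+\frac12|\na\Sigma|^2$ satisfies
\begin{equation}\label{bohm}
(y+U)\cdot\na\Phi+2\Phi+\na U:\na^2\Sigma=0 .
\end{equation}
\end{lemma}
{\it Proof.} Take the gradient of the second equation and subtract the
first one. This gives (\ref{bd}). When $q=\na\Sigma$ and $\eps=1$, add
the divergence of (\ref{bd}) to its scalar product with $q$. The terms
containing $\omega$ cancel, and we get (\ref{bohm}).

\vspace{10pt}

The key ingredient is the next result, which is proved in Section
\ref{sec:constr}.

\begin{prop}\label{prop}
There exist $a>4$, an integer $\nu\geq1$ and a solution
$(\Sigma,U)\in C^\infty(\R^2)$ of (\ref{prof}), with $\Sigma$ even and
$U$ odd, such that:

(i) The symmetric part of $\na U(0)$ is $\frac a2I$. Every trajectory
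of $y+U$ other than $0$ comes from $0$ and goes to infinity.

(ii) In polar coordinates, as $r\to\infty$,
\begin{align*}
\Sigma&=a\log r+\Theta(\theta)+\sum_{1\leq k<\nu a}r^{-k/\nu}\Sigma^{(k)}(\theta)+O(r^{-a}),\\
U/r&=\sum_{1\leq k<\nu a}r^{-k/\nu}U^{(k)}(\theta)+O(r^{-a}).
\end{align*}
The coefficients are smooth, and $r\pa_r$ and $\pa_\theta$ can be
applied to these expansions any number of times.
\end{prop}

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

We put the singularity at $(t,x)=(0,0)$. Scalar functions are even in
$x$ and vector fields are odd. Proposition \ref{prop} remains true if
$\nu$ is replaced by a multiple, so $\nu$ is as large as we like. Set
$$
R=(t^{2\nu}+|x|^2)^{1/2},\qquad T=R^{1/\nu},\qquad K=\lfloor\nu(1+a/2)\rfloor .
$$
On the torus, $|x|$ is replaced away from the origin by a smooth
positive function. Since $|y|^{-1/\nu}=-t\,|x|^{-1/\nu}$, the
expansions in (ii) are Taylor expansions in $t$. Hence
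\begin{equation}\label{symb}
\big|(T\pa_t)^k(R\na)^j(\sigma^*-a\log R)\big|+\frac TR\big|(T\pa_t)^k(R\na)^ju^*\big|\leq C_{j}
\end{equation}
for all $j$ and all $k\leq\nu a-2$, in particular for $k\leq K+10$.

The proof has five steps. We first build an approximate solution. In
Steps 2 to 4 we show that the linearized equation can be solved with
decay at the singular point, up to finitely many sources which vanish
near $t=0$. The last step is a fixed point argument.

\vspace{10pt}
\noindent{\bf Step 1: Approximate solution.}

\begin{lemma}\label{lem:app}
There is a pair $w^0=(\sigma^0,u^0)$ on $[-1,0]\times\T^2$, smooth for
$t<0$, such that near the singular point
$$
\sigma^0-\sigma^*=O(T^{9/10}),\qquad u^0-u^*=O(RT^{-1/10}),
$$
with the same bounds after applying $(T\pa_t)^k(R\na)^j$, $k\leq K+5$,
and such that $\pa_t^k\cF(w^0)=0$ for $t=0$, $x\neq0$, $k\leq K$. The
value $w^0(0,\cdot)$ can be any smooth extension to
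$\T^2\setminus\{0\}$ of a certain germ at $x=0$.
\end{lemma}
{\it Proof.} Say that $g(x)$ has order $\kappa$ if
$|\na^jg|\lesssim|x|^{\kappa-j}$ near $0$ for all $j$. Say that a
correction $\sum_{k\leq K+1}t^k(\phi_k,v_k)$, or an error
$\sum_{k\leq K}t^k(F_k,G_k)$, has gain $c$ if $\phi_k,v_k,F_k,G_k$ have
respective orders
$$
\frac{c-k}\nu,\qquad 1+\frac{c-k-1}\nu,\qquad\frac{c-k-1}\nu,\qquad-1+\frac{c-k-1}\nu .
$$
The Taylor polynomial of $\cF(\sigma^*,u^*)$ has gain $1$.

Let $\cN$ be the linearization of the reduced system at
$(\sigma^*,u^*)$. Modulo $t^{K+1}$, the equation $\cN(\phi,v)=(F,G)$ is
triangular. With $\phi_0=0$ and $v_{K+1}=0$, it determines
$v_0,\phi_1,v_1,\dots$ in this order, by inverting
$\Delta+\na(a\log|x|+\Theta)\cdot\na$. By separation of variables, this
operator has a right inverse from order $\kappa-2$ to order $\kappa$,
for $\kappa$ outside a discrete set. So an error of gain $c\geq1$ is
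removed by a correction of gain $c-1/10$. The new error comes from
inertia, pressure and products of corrections, and it has gain
$c+1/2$. After finitely many iterations the gain is as large as we wish.

We take the constant term of the resulting polynomial as our germ,
extend it to the torus, and compute $K+1$ time derivatives at $t=0$
from the equation $\cF=0$. Near $x=0$ they differ from those of the
polynomial by functions of very high order. Finally we add to a cutoff
of $(\sigma^*,u^*)$ the polynomial in $t$ which produces these
derivatives, multiplied by $\chi(t/|x|^{1/\nu})$.

\vspace{10pt}
\noindent{\bf Step 2: Estimate of the highest derivatives.}

On a time interval $\{t\leq t_1\}$, $t_1\leq0$, set
$$
\|g\|_M^2=\sum_{k\leq K,\ j+k\leq M}\int|(T\pa_t)^k(R\na)^jg|^2\,\frac{dx\,dt}{R^2T}.
$$
For $M\geq K+2$ this is an algebra norm which controls $L^\infty$:
after scaling it is locally the norm of $L^2_tH^M_x\cap H^K_tH_x^{M-K}$.
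For $\delta\in[1/4,3/4]$ we define
\begin{align*}
\|(\phi,v)\|_{X^M}&=\|T^{-\delta}\phi\|_M+\|T^{1-\delta}R^{-1}v\|_{M+1},\\
\|(F,G)\|_{Y^M}&=\|T^{1-\delta}F\|_M+\|T^{1-\delta}R\,G\|_{M-1}.
\end{align*}
We write $X$ and $Y$ for the corresponding weighted $L^2$ spaces, with
no derivatives. On the torus, elements of all these spaces vanish for
$t\leq-1$.

Let $\cL$ be the linearization of $\cF$ at $w^0$, and let
$\cL_{v'}(\phi,v)=\cL(\phi,v)+(v'\cdot\na\phi,0)$.

\begin{lemma}\label{lem:top}
There is $M_0\geq K+5$ such that, for $M\geq M_0$ and $(0,v')$ small
in $X^M$, smooth pairs $w=(\phi,v)$ satisfy
\begin{equation}\label{top}
\|w\|_{X^M}\leq C_M\big(\|\cL_{v'}w\|_{Y^M}+\|w\|_X\big),
\end{equation}
uniformly in $t_1$ and $\delta$. The same estimate holds for $\cN$,
for $w$ compactly supported in $((-\infty,0]\times\R^2)\setminus\{0\}$.
\end{lemma}
{\it Proof.} We first construct a length $\mathfrak l\asymp R$ such that
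\begin{equation}\label{length}
(\pa_t+u^0\cdot\na)\log\mathfrak l-e\cdot\na u^0e\leq-c/T\qquad\mbox{for all unit vectors }e.
\end{equation}
Consider $u^*$ in place of $u^0$. By (i), $\mathfrak l=R$ works for
small $y$. Again by (i), there is a bounded function $\mathfrak e(y)$,
constant near $0$ and nondecreasing along $y+U$, with
$(\pa_t+u^*\cdot\na)\mathfrak e\gtrsim1/T$ outside a given
neighborhood of $y=0$. Indeed, $-(1-\chi(|y|))|y|^{-1/\nu}$ has this
property for large $y$, and we add to it a large multiple of a
function of the flow time from a small circle, increasing on a long
interval and constant outside. Then $\mathfrak l=Re^{-A\mathfrak e}$
works for large $A$. By Lemma \ref{lem:app} it also works for $u^0$
near the singular point, and a further factor $e^{-A't}$ takes care of
the rest of the torus.

{\it Space derivatives.} Let $\mu=\mathfrak l^{2M}T^{-2\delta}R^{-2}$ and
$$
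I=\int\mu\,T^{-1}|\na^M\phi|^2\,dx\,dt,\qquad J=\int\mu\,T|\na^{M+1}v|^2\,dx\,dt .
$$
Apply $\na^M$ to the two equations, and test them with
$\mu\na^M\phi$ and $T\mu\na^Mv$. In the second one, integrate by parts
once in the terms containing $\na^{M+1}\phi$ or the source. The terms
at $t=t_1$ have the good sign. Using (\ref{length}) and
$|\na u^0|\lesssim1/T$, we obtain
$$
(cM-C)\,I\leq CJ+\dots,\qquad J\leq CI+\dots,
$$
with $c$ and $C$ independent of $M$. Each omitted term contains a
source, or the small factor $v'$, or a factor with fewer derivatives.
For large $M$, interpolation gives (\ref{top}) for all terms without
time derivative.

{\it Time derivatives.} We proceed by induction on their number $k$.
The first equation expresses $\pa_t^k\phi$ through terms with fewer
time derivatives. The energy estimate for the heat operator then
bounds the space derivatives of $\pa_t^kv$ by known terms and by the
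weighted $L^2$ norm of $\pa_t^kv$. For $k<K$ we interpolate the latter
between $v$ and $z=\pa_t^Kv$. Let $\|z\|$ be the contribution of $z$
itself to $\|w\|_{X^M}$. We have shown that all terms other than $z$
and its space derivatives are bounded by the right hand side of
(\ref{top}) plus an arbitrarily small multiple of $\|z\|$, and that it
only remains to estimate $\|z\|$.

With $\rho^0=e^{\sigma^0}\asymp R^a$, the choice of $K$ gives
$$
\|z\|^2\asymp\int\rho^0T^\kappa R^{-2}|z|^2\,dx\,dt,\qquad
\kappa=2K+1-2\delta-2\nu-\nu a\in[-3,1].
$$
We test the equation for $z$ with $\rho^0T^\kappa z$. The viscous
operator is symmetric for the weight $\rho^0$, and produces
$\int\rho^0T^\kappa|\na z|^2$. In a small region $\{T<T_0\}$ this
controls $\int\rho^0T^\kappa R^{-2}|z|^2$, by Poincar\'e's inequality
on circles ($z$ is odd), with a constant depending only on the
profile. Since $|\na T|/T\leq1/(\nu R)$, the term containing
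$\na T^\kappa$ is absorbed for large $\nu$. The terms coming from
$\pa_t(\rho^0T^\kappa)$ and from convection have an extra factor
$R^2/T$, and are absorbed for small $T_0$. In $\{T\geq T_0\}$, the
second equation expresses $z$ through terms with fewer time
derivatives. This proves (\ref{top}).

For $\cN$ the proof is the same, with elliptic estimates in place of
parabolic ones and without the region $\{T\geq T_0\}$.

\vspace{10pt}
\noindent{\bf Step 3: Choice of the weight.} We fix $M=M_0+1$.

\begin{lemma}\label{lem:mellin}
There is $\delta\in(1/4,3/4)$ such that, for every $\eta'>0$,
$$
\|w\|_X\leq\eta'\|w\|_{X^M}+C_{\eta'}\|\cN w\|_Y
$$
for all $w\in X^M$ compactly supported in
$((-\infty,0]\times\R^2)\setminus\{0\}$.
\end{lemma}
{\it Proof.} In the components $(\phi,Tv/R)$ and $(TF,TRG)$, the
operator $\cN$ commutes with the dilations $(t,x)\mapsto(ct,c^\nu x)$.
Its action on functions homogeneous of degree $z\in\mathbb C$ defines
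operators $\cN(z)$, polynomial in $z$, on the compact hemisphere
$\{T=1\}$. We let them act from the completion of smooth functions in
the graph norm of $X^{M_0}\to Y^{M_0}$, which does not depend on $z$.
This domain contains every homogeneous solution of class $X^M$,
because the first equation gives $\phi$ one more time derivative.

For $1/4<\Re z<3/4$, apply (\ref{top}) with $\delta=\Re z$ to long
cutoffs of homogeneous functions. We find that $\cN(z)$ has closed
range and finite dimensional kernel. Moreover, applying
$t\pa_t+\nu x\cdot\na$ shows that
\begin{equation}\label{euler}
|z|\,\|w\|_X\lesssim\|w\|_{X^{M_0}}
\end{equation}
on the hemisphere, so $\cN(z)$ is injective for large $|z|$. A
holomorphic family of such operators which is injective at one point
is injective outside a discrete set. We choose $\delta$ so that the
line $\Re z=\delta$ avoids this set.

On this line the desired inequality holds for $\cN(z)$, by
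(\ref{euler}) when $|z|$ is large, and by injectivity and Rellich's
theorem when $|z|$ is bounded. We conclude by Plancherel's theorem in
the variable $\log T$.

\vspace{10pt}
\noindent{\bf Step 4: Solvability of the linearized equation.}

On $\{t\leq t_1\}$ with $t_1<0$, $\cL_{v'}$ is a nondegenerate linear
hyperbolic-parabolic system. Its forward problem is well posed from
$Y^M$ to $X^M$, by the usual energy estimate and (\ref{top}). Let
$\cL^{-1}$ be the forward solution operator.

\begin{lemma}\label{lem:onto}
There is a finite dimensional space $E\subset C_c^\infty((-1,0)\times\T^2)$
with the following property. For every $F\in Y^M$ (on $\{t\leq0\}$)
there is a unique $e\in E$ such that $\cL^{-1}(F+e)\in X^M$, and
$\|\cL^{-1}(F+e)\|_{X^M}+|e|\lesssim\|F\|_{Y^M}$.
\end{lemma}
{\it Proof.} Let $Y_0=\{F\in Y^M:\cL^{-1}F\in X^M\}$. We first show
that $Y_0$ has finite codimension.

Let $w=\cL^{-1}F$ on $\{t\leq t_1\}$, with $t_1<0$ small. Extend $w$ up
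to $t=0$ by a reflection of order $K$, and multiply it by
$\chi(T/T_0)(1-\chi(T/At_1))$, with $A$ large and $T_0$ small. We apply
Lemma \ref{lem:mellin} to the result. The strip $t_1<t<0$ has relative
width $O(1/A)$, so it contributes $O(A^{-1/2})\|w\|_{X^M}$ to the $Y$
norm. The difference $\cL-\cN$ contributes $O(T_0^{9/10})\|w\|_{X^M}$.
The commutators with the cutoffs are estimated by interpolation.
Choosing $\eta'$, then $A$ and $T_0$, and using (\ref{top}), we get
$$
\|w\|_{X^M}\lesssim\|F\|_{Y^M}+\|w\,1_{T\geq T_0}\|_X+\|w\,1_{T\leq2A|t_1|}\|_X
\qquad\mbox{on }\{t\leq t_1\}.
$$
After scaling, the last two terms involve fixed compact sets. By
Rellich's theorem they can be absorbed when $w$ satisfies $n_0$ linear
conditions, with $n_0$ independent of $t_1$. So every subspace of
$Y^M$ of dimension $n_0+1$ contains, for each $t_1$, a unit vector
whose solution is bounded by a fixed constant on $\{t\leq t_1\}$.
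Letting $t_1\to0$ we find a unit vector of $Y_0$ in this subspace. Thus
$Y_0$ has codimension at most $n_0$. Being the range of a closed
operator, it is then closed, and $\cL^{-1}$ is bounded on it.

It remains to see that $Y_0+C_c^\infty((-1,0)\times\T^2)$ is dense in
$Y^M$, for then $Y_0$ has a complement $E$ as required. Smooth sources
$F$ vanishing near the singular point are dense. For such an $F$, we
can compute the Taylor coefficients at $t=0$ of a solution of
$\cL w=F$, $w(0)=0$. This gives a smooth $w$, vanishing near the
singular point and for $t\leq-1$, such that $F-\cL w$ vanishes at $t=0$
with $K$ time derivatives. Such a function is a limit in $Y^M$ of
elements of $C_c^\infty((-1,0)\times\T^2)$.

\vspace{10pt}
\noindent{\bf Step 5: The nonlinear equation.}

For $t_1<0$, let $\Pi$ be the orthogonal projection onto $\cL^{-1}E$ in
the space $X$ on $\{t\leq t_1\}$. For $e\in E\setminus\{0\}$, the norm
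of $\cL^{-1}e$ in this space tends to infinity as $t_1\to0$, by
(\ref{top}). So it is at least $|e|$ on $E$ for small $t_1$.

Suppose that $\cL w=F+e$ on $\{t\leq t_1\}$, with $e\in E$ and
$\Pi w=0$. Extend $F$ boundedly to $\{t\leq0\}$, and let $w_1$ be the
solution given by Lemma \ref{lem:onto}. Then $w=(I-\Pi)w_1$, so
$\|w\|_X+|e|\lesssim\|F\|_{Y^M}$. If instead $\cL_{v'}w=F+e$, we apply
this with the source $F-(v'\cdot\na\phi,0)$, and use (\ref{top}) with
$M+1$. For $v'$ small we obtain, uniformly in $t_1$,
\begin{equation}\label{inv}
\|w\|_{X^{M+1}}+|e|\lesssim\|F\|_{Y^{M+1}} .
\end{equation}
In particular $e\mapsto\Pi\cL_{v'}^{-1}e$ is injective, hence
bijective. So every $F$ gives exactly one such pair $(w,e)$.

Now write $\cF(w^0+w)=\cF(w^0)+\cL_vw+\mathcal Q(w)$. The remainder has
only a second component, made of $v\cdot\na v-\na\phi\cdot\na v$ and of
the nonlinear part of the pressure. Hence
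$\|\mathcal Q(w)\|_{Y^{M+1}}\lesssim\|w\|^2_{X^{M+1}}$ for small $w$. By
Lemma \ref{lem:app} and $\delta<9/10$, the source
$\chi(t/t_0)\cF(w^0)$ tends to $0$ in $Y^{M+1}$ as $t_0\to0$. To
$w'=(\phi',v')$ we associate the solution of
$$
\cL_{v'}w=-\chi(t/t_0)\cF(w^0)-\mathcal Q(w')+e,\qquad e\in E,\qquad\Pi w=0 .
$$
By (\ref{inv}), for small $t_0$ this map preserves a small ball of
$X^{M+1}$, whose radius is independent of $t_1$. The ball is compact
in $X$, and the map is continuous by uniqueness. Schauder's theorem
gives a fixed point. Letting $t_1\to0$, we obtain $w$, as small as we
wish in $X^{M+1}$ on $\{t\leq0\}$, with
$$
\cF(w^0+w)=(1-\chi(t/t_0))\cF(w^0)+e .
$$
The right hand side and the data at $t=-1$ are smooth. By persistence
of regularity, $(\sigma,u)=w^0+w$ is $C^\infty$ for $t<0$. The right
hand side vanishes on some interval $[-T^*,0)$, on which we therefore
have a smooth solution of (\ref{ns}).

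Sobolev's inequality gives
$|\phi|+R|\na\phi|+TR^{-1}|v|+T|\na v|\lesssim T^\delta$. Hence
$\rho\asymp R^a$, $|\na\sigma|\lesssim1/R$, $|\na u|\lesssim1/T$ and
$\div u(t,0)\sim\nu a/|t|$. For $2\nu>p$ this proves all the
statements of the theorem except (\ref{small}).

To get (\ref{small}) we use the freedom left in Lemma \ref{lem:app}.
We cut off the germ of $u^0(0)$ in a small disk. We replace the germ
of $e^{\sigma^0(0)/2}$ by $\psi+(1-\psi)e^{\sigma^0(0)/2}$, where
$0\leq\psi\leq1$ vanishes near $0$, equals $1$ outside a small disk,
and has $\|\na\psi\|_{L^2}$ small. This is possible in dimension two.
Then $w^0(0)$ satisfies (\ref{small}) with room to spare. So does the
solution at time $-T^*$, if $w$ and $T^*$ are small. A translation in
time ends the proof.

\section{Proof of Proposition \ref{prop}}\label{sec:constr}

The notation of this section is independent of that of Section
\ref{sec:proof}. We look for a profile $(\Sigma,U/\eps^2)$ with $\eps$
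small. We identify $\R^2$ with $\mathbb C$ and write $y=re^{i\theta}$,
$\xi=\log r$, $U=e^{i\theta}W$ and $W=u+iv$. Then (\ref{prof}) becomes
\begin{align}
&W_{\xi\xi}+(\pa_\theta+i)^2W+\Sigma_\xi W_\xi+\Sigma_\theta(\pa_\theta+i)W=0,\label{e1}\\
&(\eps^2r+u)\Sigma_\xi+v\Sigma_\theta+u_\xi+u+v_\theta=\eps^2ar.\label{e2}
\end{align}
A prime stands for $\pa_\xi$, and $\pa=(\pa_\xi,\pa_\theta)$. The mean
of $g$ in $\theta$ is $\bar g$, and $\tilde g=g-\bar g$. The functions
$\Sigma$ and $W$ will have period $2\pi/m$, with $m$ even, and
$$
a\in\big[\tfrac52m^2,\tfrac52m^2+1\big],\qquad\beta=a/2 .
$$
Let $s_j$ be the positive root of $s^2+as=j^2$, and let
$\lambda=1-s_1$. As $m\to\infty$,
$$
s_1\to0,\qquad s_{m},\,s_{m\pm1}\to0.4,\qquad s_{2m-1},\,s_{2m}\to1.6 .
$$
We fix $m$ large. In particular, these exponents and those of Lemma
\ref{lem:ric} for $n=m$ are within $10^{-3}$ of their limits. All
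estimates are uniform in $a$. In Steps 1 and 2, the bounds stated for
the functions that we construct hold with all their derivatives.

\vspace{10pt}
\noindent{\bf Step 1: The averaged system.}

Insert $\Sigma=S(r)+\eps\Sigma_1$ and $W=if(r)+\eps W_1+\eps^2V(r)$ in
(\ref{e1})-(\ref{e2}), where $\Sigma_1$ and $W_1=u_1+iv_1$ have zero
mean. Set $b=S'$ and $\cP=\pa_\xi^2+b\pa_\xi+(\pa_\theta+i)^2$. The
orders $1$ and $\eps$ give
\begin{gather}
f''+bf'=f,\label{f}\\
\cP W_1+if'\Sigma_{1\xi}-f\Sigma_{1\theta}=0,\qquad
f\Sigma_{1\theta}+u_{1\xi}+(1+b)u_1+v_{1\theta}=0.\label{wave}
\end{gather}
At order $\eps^2$ we keep the mean of (\ref{e2}) and of the real part
of (\ref{e1}):
\begin{equation}\label{mean}
\begin{array}{l}
V''+bV'-V=-\ov{\Sigma_{1\xi}u_{1\xi}+\Sigma_{1\theta}(u_{1\theta}-v_1)},\\[4pt]
(r+V)b+V'+V=ar-\ov{u_1\Sigma_{1\xi}+v_1\Sigma_{1\theta}} .
\end{array}
\end{equation}

Consider a wave of frequency $n\geq m$,
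$(u_1,v_1,\Sigma_1)=\Re\big[(P,iQ,\frac{iG}{nf})e^{in\theta}\big]$.
Set $\ell=f'/f$, $E=P'+P$ and $H=Q'+(\ell G-P)/n$. Then
$\ell'=1-b\ell-\ell^2$, and (\ref{wave}) is equivalent to $G=E+bP-nQ$ and
\begin{equation}\label{ode}
\begin{array}{ll}
P'=E-P,&E'=-bE+n^2P-nQ,\\[4pt]
Q'=H+\ell Q-\frac\ell nE+\frac{1-\ell b}nP,\qquad&H'=-bH+n^2Q-(2n-\frac1n)P .
\end{array}
\end{equation}
We take $f\sim r$ at the origin, so that $0<\ell\leq1$ as long as
$b\geq0$. The vectors ${\bf x}=(P,Q-\ell P/n)$ and ${\bf y}=(E,H)$ then
satisfy
\begin{equation}\label{xy}
{\bf x}'={\bf y}+\mathrm{diag}(-1,\ell)\,{\bf x}+O(\tfrac1n){\bf x}+O(\tfrac1n){\bf y},\qquad
{\bf y}'=-b{\bf y}+n^2{\bf x}+O(n){\bf x},
\end{equation}
with real matrices and absolute constants, however large $b$ may be.

\begin{lemma}\label{lem:ric}
Assume that $b\geq0$ and that $b$ decays exponentially as
$\xi\to-\infty$. Let $\kappa'=n^2-b\kappa-\kappa^2$,
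$\kappa(-\infty)=n$. The solutions of (\ref{ode}) which tend to $0$ at
$-\infty$, called regular, form a plane on which
\begin{equation}\label{ric}
{\bf y}=\kappa\big(I+O(\tfrac1n)\big){\bf x},\qquad
{\bf x}'=\big(\kappa+\mathrm{diag}(-1,\ell)+O(\tfrac{1+\kappa}n)\big){\bf x}.
\end{equation}
If instead $b=a$ and $\ell=s_1$, two exponents of (\ref{ode}) have real
part less than $-a/2$. The other two are $s_n-1$ and $s_n+s_1$, up to
$O((1+s_n)/n)$.
\end{lemma}
{\it Proof.} We have $0<\kappa\leq n$. A family of planes
${\bf y}=\kappa(I+{\bf K}){\bf x}$ is invariant when
$$
{\bf K}'=-\Big(\frac{n^2}\kappa+\kappa\Big){\bf K}-\kappa{\bf K}^2+O\Big(\frac n\kappa\Big).
$$
So the ball $|{\bf K}|\leq C/n$ is forward invariant, for any large
fixed $C$ and $n$ large. For constant coefficients it contains an
equilibrium, by Brouwer's theorem. When $b=0$ and $\ell=1$, the
exponents are $\pm n\pm1$, and this equilibrium is the regular plane.
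This proves (\ref{ric}). When $b=a$ and $\kappa=s_n$, the equilibrium
gives the last two exponents. Finally, by (\ref{xy}), the derivative of
$e^{a\xi}{\bf x}\cdot{\bf y}$ along real solutions is positive
definite. Since ${\bf x}\cdot{\bf y}$ has signature $(2,2)$, exactly
two exponents have real part less than $-a/2$.

\begin{lemma}\label{lem:avg}
System (\ref{f})-(\ref{mean}) has a solution on the whole cylinder,
continuous in $a$, whose wave has frequency $m$. The drift
$D=V+\ov{\Sigma_1u_1}$ satisfies $r+D\asymp r$. As $r\to0$,
$$
b=O(r^{2m-2}),\quad f\sim r,\quad V-\beta f=O(r^{2m-1}),\quad W_1=O(r^{m-1}),\quad\Sigma_1=O(r^m).
$$
As $r\to\infty$, we have $f\sim f_\infty r^{s_1}$, $V=O(f)$, $D=O(f)$
and $b-a=O(f/r)$. Moreover $|W_1|+f|\Sigma_1|=O(r^{0.405})$, and $W_1$
is not $O(r^{0.39})$.
\end{lemma}
{\it Proof.} For complex amplitudes, let
$[A,B]=\frac12(\Re A\,\Im B-\Im A\,\Re B)$. With
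$D_1=V'+\ov{\Sigma_1u_{1\xi}}$, equations (\ref{wave}) and (\ref{ode})
turn (\ref{mean}) into $(r+D)b+D'+D=ar$ and
$$
D'=D_1+\frac{[P,Q+H]}f,\qquad D_1'+bD_1=D-\frac{[E+bP,Q]}f .
$$
Eliminating $D_1$ with the help of (\ref{ode}), we find
\begin{equation}\label{force}
D''+bD'-D=-\mathcal R,\qquad
\mathcal R=-\frac1f\Big((m^2-1)[P,Q]+\big[E-\ell P,\,H+\tfrac1mE\big]\Big).
\end{equation}
In terms of $z=r/(r+D)$, the two equations for $D$ and $b$ become
\begin{equation}\label{lv}
z'=z\big(2+b-(2+a)z\big),\qquad b'=(1-z)b+z\mathcal R/r .
\end{equation}

For $b=0$, $f=r$ and $n=m$, system (\ref{ode}) has the solution
\begin{equation}\label{start}
(P,Q)=r^{m-1}(1,1)+i\,r^{m+1}(m,-3m-2),
\end{equation}
for which $[P,Q]<0$ and $\mathcal R=4m(m^2-1)r^{2m-1}$. Picard
iteration from $\xi=-\infty$ gives a solution of (\ref{f}), (\ref{ode})
and (\ref{lv}) in which $b$, $z-2/(2+a)$ and $f/r-1$ are $O(r^{2m-2})$,
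and $(P,Q)$ differs from (\ref{start}) by $O(r^{3m-3})$. For small $r$
we have $b>0$.

We now follow this solution. As long as $b\geq0$, Lemma \ref{lem:ric}
gives
\begin{align*}
\mathcal R&=-\big(m^2+\kappa^2+O(m)\big)[P,Q]/f,\\
\big([P,Q]/f\big)'&=\big(2\kappa-1+O(\tfrac{1+\kappa}m)\big)[P,Q]/f .
\end{align*}
Thus $\mathcal R$ stays positive and locally bounded, and $b$ stays
positive. The inequality $z\leq(2+b)/(1+a)$ is also preserved: in the
case of equality, $z'=-z^2<b'/(1+a)$. It follows that
$$
\frac{b\,(a-1-b)}{1+a}\leq b'\leq b+\frac{2+b}{1+a}\,\frac{\mathcal R}r .
$$
The upper bound shows that the solution is global. The lower bound
shows that $b\geq a-2$ for large $r$. Hence
$\limsup\kappa\leq m^2/(a-2)<0.41$, so $[P,Q]/f$ and $\mathcal R$ decay
exponentially in $\xi$.

The function $\mathcal H=z-\log z+b-a\log b$ satisfies
$$
\mathcal H'\leq-(2+a)(z-1)^2+z\mathcal R/r .
$$
So it is bounded, and $(z,b)\to(1,a)$ by LaSalle's principle. This
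point is a hyperbolic sink, so the convergence is exponential. The
bounds on $f,D,V,b$ now follow from (\ref{f}), (\ref{force}), the
equation $(r+D)b+D'+D=ar$ and $\ov{\Sigma_1u_1}=[G,P]/(mf)$. By
(\ref{ric}), no regular solution decays like $r^{-a/2}$, so the growth
rates on the regular plane are the two exponents close to $-0.6$ and
$0.4$. The real and imaginary parts of $(P,Q)$ span this plane, which
gives the statement on $W_1$.

\vspace{10pt}
\noindent{\bf Step 2: The linearized equation.}

For $\tau\in[0,1]$ we set
$$
V_\tau=\beta f+\tau^2(V-\beta f),\qquad D_\tau=\beta f+\tau^2(D-\beta f),
$$
and we define $a_\tau(r)$ by $ra_\tau=(r+D_\tau)b+D_\tau'+D_\tau$. Then
$r+D_\tau\asymp r$ and $a_1=a$. We call $(E_\tau)$ the system
(\ref{e1})-(\ref{e2}) with $a_\tau$ in place of $a$. Its averaged
system is solved by $(S,f,V_\tau,\tau\Sigma_1,\tau W_1)$. The radial
pair $(S,W_0)$, with $W_0=(i+\eps^2\beta)f$, solves $(E_0)$ exactly.
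Let $\omega_0$ be its vorticity.

Lemma \ref{lem:bd} lets us rewrite $(E_\tau)$. Let
${\bf n}=\cV^\perp/|\cV|$, $\psi=\arg\cV$ and
$$
\zeta=q\cdot{\bf n}-(\omega-\omega_0)/|\cV| .
$$
The normal component of (\ref{bd}) shows that $\curl q=0$ is equivalent to
\begin{multline}\label{zeta}
\dot\zeta+\eps^2\zeta=-(\omega-\omega_0)\,\cV\cdot\na\frac1{|\cV|}\\
+\frac{\dot\omega_0+(\omega-\dot\psi)\,\cV\cdot q-\eps^2(\omega-\omega_0)}{|\cV|}
+\eps^2{\bf n}\cdot\na a_\tau .
\end{multline}
Since $\cV\cdot q=\eps^2a_\tau-\div U$, the right hand side involves
only $U$ and $\na U$. So $q$ is as regular as $\na U$, and (\ref{e1})
then gains one derivative on $U$.

The slope of the streamlines of the radial solution is
$\hh=\eps^2(r+\beta f)/f$. It reaches size one at the radius
$r_*\asymp\eps^{-2/\lambda}$ defined by $\eps^2r_*=f_\infty r_*^{s_1}$.
We set $s=0.41$ and use the weights
$$
\varpi_\alpha=\left\{\begin{array}{ll}r^{m+2},&r\leq1,\\ r^\alpha,&1\leq r\leq r_*,\\
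r_*^\alpha(r/r_*)^s,&r\geq r_*,\end{array}\right.
\qquad
\varpi^\flat_\alpha=\left\{\begin{array}{ll}r^{m+1},&r\leq1,\\
\min(r,r_*)^{\alpha-s_1},&r\geq1 .\end{array}\right.
$$
We write $\|g\|_{k,\varpi}=\sum_{j\leq k}\sup|\pa^jg|/\varpi$. The
linearization at $(S,W_0)$ is
$$
\cA(\phi,w)=\left(\begin{array}{c}
\cP w+\phi_\xi W_0'+i\phi_\theta W_0\\[2pt]
f(\hh\phi_\xi+\phi_\theta)+\Re\big(w_\xi+(1+b)w-iw_\theta\big)\end{array}\right).
$$
If we center $\xi$ at $\log r_*$, normalize $w$ and let $\eps\to0$, the
equation $\cA=0$ becomes
\begin{equation}\label{trans}
\begin{array}{l}
w_{\xi\xi}+aw_\xi+(\pa_\theta+i)^2w+e^{s_1\xi}(is_1\phi_\xi-\phi_\theta)=0,\\[3pt]
e^\xi\phi_\xi+e^{s_1\xi}\phi_\theta+\Re\big(w_\xi+(1+a)w-iw_\theta\big)=0 .
\end{array}
\end{equation}
The proof of the next lemma is given in Appendix \ref{app}.

\begin{lemma}\label{lem:liou}
Let $(\phi,w)$ be a solution of (\ref{trans}) of frequency
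$n\in\{m,2m,\dots\}$. Assume that $|w|+|\pa w|+e^{s_1\xi}|\pa\phi|$ is
$O(e^{\alpha\xi})$ at $-\infty$ and $O(e^{s\xi})$ at $+\infty$. Then
$(\phi,w)=0$ if $\alpha\geq0.41$. The same holds if $n=m$,
$\alpha=0.39$ and $\phi\to0$ at $+\infty$.
\end{lemma}

\begin{lemma}\label{lem:lin}
Let $\alpha\in\{0.41,0.49\}$ and let $\eps$ be small. For $F$ with zero
mean, $\cA(\phi,w)=F$ has a unique solution with zero mean in the
spaces below, and for each $k$ there is $k'$ such that
$$
\|w\|_{k,\varpi_\alpha}+\|\phi\|_{k,\varpi^\flat_\alpha}\leq C_k\|F\|_{k',\varpi_\alpha},
$$
uniformly in $\eps$. This remains true if the weights are multiplied
by $\min(r,1)$.
\end{lemma}
{\it Proof.} We work with one frequency $n\neq0$, and $\|\cdot\|$ is the
supremum norm with weight $\varpi_\alpha$. Let $Z/r$ be the variation
of $\zeta$. Linearizing (\ref{zeta}) we get
\begin{equation}\label{Z}
\hh(Z'-cZ)+inZ=g,\qquad c=\frac{\beta f}{r+\beta f},
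\end{equation}
where $fg$ is a combination of $w,\pa w,F,\pa F$ with bounded smooth
coefficients. Up to terms $O(|w|+|\pa w|+|F|)/(f+\eps^2r)$, we have
$\pa\phi=O(Z)$ and $\phi_\theta=O(\hh Z)$.

The derivative $\Im w'$ enters $g$ only through $\omega$ and
$\dot\psi$. Their variations are multiplied in (\ref{zeta}) by $\eps^2$
or by derivatives of radial functions along $\cV$, so the coefficient
of $\Im w'$ is $O(\hh)$. Also, $Z$ enters the equation for $\Re w''$
with a coefficient $O(\hh f)$. Therefore
$$
|g'|/|n|\lesssim\hh|Z|+\big(|w'|+|n||w|+|F|+|\pa F|+|\pa^2F|\big)/f .
$$
For $r\leq r_*$ we integrate from $-\infty$ the equation for
$Z_1=Z-g/(in)$,
$$
Z_1'+(in/\hh-c)Z_1=-(g'-cg)/(in).
$$
The growth rate $c+C\hh$ is less than $2$ for $r\leq1$, and has a
bounded integral in $\xi$ over $1\leq r\leq r_*$. For $r\geq r_*$ we
integrate (\ref{Z}) directly. We obtain
\begin{equation}\label{phiw}
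\|\pa\phi\|_{0,\varpi_\alpha^\flat}\lesssim\|w'\|+|n|\|w\|+\|F\|_{2,\varpi_\alpha}.
\end{equation}

We claim that $\|w'\|+|n|\|w\|\lesssim\|F\|_{2,\varpi_\alpha}$. For
large $|n|$ this follows from (\ref{phiw}) and from
$|n|\|w'\|+n^2\|w\|\lesssim\|\cP w\|$. For a fixed $n$, suppose that it
fails along a sequence $\eps\to0$. Normalize
$\sup(|w|+|w'|)/\varpi_\alpha=1$, and recenter at a radius where the
supremum is almost attained. By (\ref{phiw}), $w''$ is controlled, so
we obtain a nonzero solution of a limit equation. There are three cases.

If the radius stays in a compact subset of $(0,\infty)$, the limit is a
regular solution of (\ref{ode}). For $|n|=m$ it is $O(r^{m+2})$ at the
origin, hence zero. For $|n|\geq2m$ it would grow at least like
$r^{0.55}$, by (\ref{ric}), which is impossible.

If the radius is comparable to $r_*$, we contradict Lemma \ref{lem:liou}.

Otherwise the limit has constant coefficients. It is (\ref{ode}) with
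$b=0$, or (\ref{ode}) with $b=a$, or $\cP w=0$ with $b=a$. The solution
is bounded on $\R$ by $e^{(m+2)\xi}$, $e^{\alpha\xi}$ or $e^{s\xi}$
respectively. None of these rates is the real part of an exponent, so
the solution is zero. The claim follows.

Differentiating (\ref{Z}) $j$ times replaces $c$ by
$c-j\hh'/\hh\leq c$. So higher derivatives are estimated in the same
way by induction, with constants polynomial in $n$, and we can sum
over $n$.

For existence, fix $\eps$ and $n$. We have an ordinary differential
system of order five for $(w,w',f\phi)$. Its exponents at $-\infty$ are
$\pm n\pm1$, and one more, of real part $1+\beta/(1+\beta)$. At
$+\infty$ they are $s_{|n|\pm1}$, $-a-s_{|n|\pm1}$ and $s_1$. The number
of exponents above the weight is the same at both ends: zero if
$|n|=m$, and two if $|n|\geq2m$. The system thus has index zero, and it
is injective.

\begin{lemma}\label{lem:mode}
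There is a solution $(\Sigma_\eps,W_\eps)$ of $\cA=0$, of frequency $m$
and continuous in $(a,\eps)$, such that
\begin{align*}
W_\eps-\chi(r/r_*)W_1&=O\big(\eps^2r^{m+1}1_{r\leq2}+r_*^{-0.085}\varpi_{0.49}\big),\\
\Sigma_\eps-\chi(r/r_*)\Sigma_1&=O\big(r_*^{-0.085}\varpi^\flat_{0.49}\big).
\end{align*}
As $r\to\infty$, $\Sigma_\eps\to\Re(\vartheta_\eps e^{im\theta})$, with
$r_*^{0.39-s_1}\leq|\vartheta_\eps|\lesssim r_*^{0.405-s_1}$.
\end{lemma}
{\it Proof.} Apply $\cA$ to $\chi(r/r_*)(\Sigma_1,W_1)$. At the origin
the leading error has size $\eps^2r^{m+1}$. It prescribes the
Laplacian and the divergence of a correction of $U$, and is cancelled
by a term $\eps^2\chi(r)(c_1r^{m+1}e^{i(1-m)\theta}+c_2y^{m+1})$. The
remaining error is $O(r_*^{-0.085}\varpi_{0.49})$, and Lemma
\ref{lem:lin} removes it. The limit of $\Sigma_\eps$ exists because
$\Sigma_\eps'=O(r^{s-1})$ for fixed $\eps$.

For the lower bound, let $\varpi$ be equal to $r^{m-1}$ for $r\leq1$
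and to $\varpi_{0.39}$ for $r\geq1$. Let
$M_\eps=\sup(|W_\eps|+|W_\eps'|)/\varpi$. Since $W_\eps\to W_1$ locally,
$M_\eps\to\infty$. We divide by $M_\eps$ and repeat the compactness
argument above; (\ref{phiw}) holds for this weight too. The supremum
can only be approached at radii comparable to $r_*$, so we obtain a
nonzero solution of (\ref{trans}) with $\alpha=0.39$. By Lemma
\ref{lem:liou}, its limit $\phi(+\infty)$ is not zero. The bound
$\phi'=O(e^{(s-1)\xi})$ is uniform along the sequence, so the limits at
$+\infty$ converge. Thus $|\vartheta_\eps|\gtrsim M_\eps r_*^{0.39-s_1}$.

\vspace{10pt}
\noindent{\bf Step 3: Streamlines and uniform regularity.}

Our approximate solution of $(E_\tau)$ is
$$
\Sigma^\tau=S+\tau\eps\Sigma_\eps,\qquad W^\tau=if+\tau\eps W_\eps+\eps^2V_\tau .
$$
For $w=W-W^\tau$ and $(g_1,g_2)=\pa\Sigma-\pa\Sigma^\tau$, we set
$\NN=\NN_1+\NN_2$, where
\begin{align*}
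\NN_1&=\eps^{-1}\|\tilde w\|_{10,\varpi_s}+\eps^{-2}\|\Re\bar w\|_{10,\varpi_{0.9}}
+\|\Im\bar w\|_{10,\varpi_{s_1}},\\
\NN_2&=\eps^{-1}\|(\tilde g_1,g_2)\|_{10,\varpi^\flat_s}+\|r\bar g_1\|_{10,\varpi_{0.9}} .
\end{align*}
We will often use that $\eps r_*^{s-s_1}\lesssim\eps^{0.18}$. If
$\NN_1\leq2\eps^{0.1}$, then $v\asymp f$ for $r\leq2r_*$. In this
region the streamlines of $\cV$ are those of
$$
\cT=\pa_\theta+p\,\pa_\xi,\qquad p=(\eps^2r+u)/v .
$$

\begin{lemma}\label{lem:flow}
Assume $\NN_1\leq2\eps^{0.1}$. On $\{r\leq2r_*\}$ there is a coordinate
$\hat\xi$, with $\hat\xi-\xi=o(1)$ in $C^2$, such that
\begin{equation}\label{hat}
\cT\hat\xi=\eps^2\,\frac{r+D_\tau}f\,(1+o(1)),
\end{equation}
where $o(1)$ tends to $0$ in $C^1$ as $\eps\to0$. Every streamline of
$\cV$ goes from $r=0$ to $r=\infty$.
\end{lemma}
{\it Proof.} We have $\tilde p=O(e)$, where $e=\eps\min(r,r^{s-s_1})$
satisfies $e=o(1)$ and $e^2\lesssim\hh(1+r)^{-0.18}$. Set
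$$
p_2=-\tilde p\,\pa_\theta^{-1}\tilde p_\xi,\qquad
\hat\xi=\xi-\pa_\theta^{-1}(\tilde p+\tilde p_2).
$$
Then $\cT\hat\xi=\bar p+\bar p_2+o(\hh)$. For large $r$ both sides of
(\ref{hat}) are equivalent to $\eps^2r/f$. For bounded $r$,
$$
\bar p+\bar p_2=\frac{\eps^2}f\Big(r+V_\tau-\frac{\tau^2}f\,
\ov{u_1v_1+u_1\pa_\theta^{-1}u_{1\xi}}\Big)+o(\eps^2).
$$
By the second equation in (\ref{wave}), the last term in the
parentheses, with its sign, is $\tau^2\ov{\Sigma_1u_1}$. This proves
(\ref{hat}). Finally $\eps^2r+u\asymp\eps^2r$ for $r\geq r_*$.

\vspace{10pt}

A streamline makes about $1/\hh$ turns while $\xi$ increases by one.
The next lemma shows that no regularity is lost over this long time.

\begin{lemma}\label{lem:reg}
A solution of $(E_\tau)$ with $\NN\leq\eps^{0.1}$ is smooth on the
cylinder, and $|\pa^{k+1}\Sigma|\leq C_k\min(r,1)$ for every $k\geq0$.
The constant $C_k$ stays bounded as $\eps\to0$.
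\end{lemma}
{\it Proof.} We begin with the region $r\leq2r_*$. Let $\mu(r)>0$ have
bounded logarithmic derivatives. We say that $B$ has class $k$ and
size $\mu$ if $B/\mu$ and $\cT B/(\mu\sqrt\hh)$ are bounded in $H^k$ of
every strip of width one. Classes are stable under products for
$k\geq2$. By assumption, $\pa\Sigma$ has class $8$ and size
$\min(r,1)$. We assume that it has class $k-1\geq8$, and show that it
has class $k$.

{\it The velocity.} By (\ref{e1}), $(W-W_0)/(f\min(r,1))$ is bounded in
$H^{k+1}$. The real part of (\ref{e1}) is
$$
u_{\xi\xi}+u_{\theta\theta}=u+2v_\theta-\Sigma_\xi u_\xi-\Sigma_\theta(u_\theta-v),
$$
in which we write $v_\theta=\cT v-pv_\xi$ and
$\Sigma_\theta=\cT\Sigma-p\Sigma_\xi$. We use this equation alternately
with the one obtained by applying $\cT$ to the equation for $W-W_0$. We
find that $u/(f\sqrt\hh)$ and $p/\sqrt\hh$ are bounded in $H^{k+1}$, and
that $W-W_0$ has class $k+1$ and size $f\min(r,1)$.

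{\it The equation for $\pa_\xi^k\zeta$.} Equation (\ref{zeta}) has the form
\begin{equation}\label{form}
\cT\zeta+\frac{\eps^2r}v\zeta=\sum A\,\cT B+\hh A_*,
\end{equation}
where $B$ is $1/|\cV|$, $r$ or $e^\Sigma-1$ (we normalize $\Sigma$ to
vanish at $r=0$). All of $A,B,A_*$ have class $k$. The product of the
sizes of $A$ and $B$, and the size of $A_*$, are $O(1/(1+r))$. Next,
$\pa_\xi\cT=\cT\pa_\xi+p_\xi\pa_\xi$, and (\ref{e2}) reads
$$
p_\xi=-J^{-1}\cT J+\eps^2(2+a_\tau)r/v,\qquad J=re^\Sigma v .
$$
So differentiation preserves the form of the right hand side of
(\ref{form}). The function $\hat\zeta=\pa_\xi^k\zeta/\hat\xi_\xi^{\,k}$
satisfies
\begin{equation}\label{zk}
\cT\hat\zeta+\Big(k\,\pa_{\hat\xi}(\cT\hat\xi)+\frac{\eps^2r}v\Big)\hat\zeta
=\sum A\,\cT B+\hh A_* ,
\end{equation}
with new $A,B,A_*$ of class $0$ and the same condition on the sizes. In
each product, one factor carries at most $k/2$ derivatives, and is
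therefore bounded in $C^1$, with its $\cT$ derivative bounded by
$C\sqrt\hh$, relative to its size.

Since $A\cT B=\cT(AB)-B\cT A$, we may assume that this factor is $A$.
Let $A_0$ be the mean of $A$ over the last turn of the streamline. One
turn changes $\xi$ by $O(\hh)$, by (\ref{hat}). So, relative to the
size of $A$, we have $\cT A_0=O(\hh)$ and $A-A_0=O(\sqrt\hh)$. Now
$$
A\,\cT B=\cT(A_0B)-B\,\cT A_0+(A-A_0)\cT B .
$$
Hence the right hand side of (\ref{zk}) is $\cT B_1+\hh B_2$, with
$(1+r)B_i$ bounded in $L^2$ of every strip.

{\it Conclusion.} We integrate the equation for the $L^2$ norm of
$(1+r)(\hat\zeta-B_1)$ on the circles $\hat\xi=\mathrm{const}$, reading
$r$ as $e^{\hat\xi}$. By (\ref{hat}), its damping rate per unit of
$\hat\xi$ is
$$
k\Big(\log\frac{r+D_\tau}f\Big)'+\frac r{r+D_\tau}-\frac r{1+r}+o(1).
$$
This rate is bounded. It is close to $1/(1+\beta)$ for small $r$ and to
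$k\lambda$ for large $r$. So $(1+r)\pa_\xi^k\zeta$ is bounded in $L^2$
of every strip. By (\ref{form}) and $\pa_\theta=\cT-p\pa_\xi$, $\zeta$
has class $k$, and then so has $\pa\Sigma$.

For $r\geq r_*$ no averaging is needed. By (\ref{e1}), $W/(\eps^2r)$ is
$O((r/r_*)^{s-1})$ in $H^{k+1}$. Then (\ref{zeta}) is an evolution
equation in $\xi$ for $r\zeta$, whose coefficients and source have this
integrable decay in $H^k$. So $r\zeta$ is bounded in $H^k$, which
completes the induction. For a fixed $\eps$ the argument applies to
every $k$, since the term $o(1)$ vanishes as $r\to0$.

\vspace{10pt}
\noindent{\bf Step 4: A priori estimate.}

\begin{lemma}\label{lem:apriori}
There is $c>0$ such that, for small $\eps$, any solution of $(E_\tau)$
with $\NN\leq\eps^{0.1}$ satisfies $\NN\leq\eps^{0.1+c}$. If $\tau=0$,
then $\NN=0$.
\end{lemma}
{\it Proof.} By Lemma \ref{lem:reg} and the equations, $W$ is
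$O(\min(r,r^s))$, and $\Sigma_\xi-a$ is $O(\eps^{-2}r^{s-1})$ for
$r\geq r_*$, with all their derivatives. We interpolate on strips. For
any $k$ and any $\delta>0$, the quantity $\NN$ computed with $k$
derivatives, and with the exponents of the weights at the origin
lowered by $0.1$, is at most
$$
\NN_*=C_{k,\delta}\,\eps^{-\delta}\NN^{1-\delta}.
$$

Let $\phi=\Sigma-\Sigma^\tau$. Since (\ref{e1})-(\ref{e2}) are quadratic,
$$
\cA(\phi,w)=F_0+F_1+F_2 .
$$
Here $F_0$ is minus the error of the approximate solution, $F_2$ is
quadratic in $(\pa\phi,w)$, and $F_1$ consists of the products of
$(\pa\phi,w)$ with $\tau\eps(\pa\Sigma_\eps,W_\eps)$ and
$\tau^2\eps^2(V-\beta f)$. We measure a source as follows:
\begin{itemize}
\item its part with zero mean, with the weight $\eps\varpi_s$;
\item the real parts of the means, with the weight $\eps^2\varpi_{0.9}$;
\item the imaginary part of the mean of the first component, with the
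weight $\varpi_{s_1}\min(1,r^{-0.05}+(r/r_*)^{0.05})$.
\end{itemize}
Then $\NN$ is bounded by the size of the source and of finitely many of
its derivatives. For the part with zero mean this is Lemma
\ref{lem:lin}. For the mean, we eliminate $\bar\phi'$ with the second
equation. This leaves two second order equations for $\Re\bar w$ and
$\Im\bar w$, independent of $\eps$. Their exponents are less than $2$ at
$-\infty$, and equal to $s_1$ and $-a-s_1$ at $+\infty$. We integrate
them from $-\infty$.

All the sources are $O(r^{2m-2})$ at the origin, so the loss of $0.1$
there is harmless. By Lemma \ref{lem:mode}, for $r\geq1$ we have
$W_\eps=O(\varpi_{0.405})$ and $\Sigma_\eps=O(\varpi^\flat_{0.405})$. We
multiply the weights, using
$\varpi^\flat_\alpha\varpi_{\alpha'}=\varpi_{\alpha+\alpha'-s_1}$ for
$r\geq1$, and find the following sizes:
\begin{equation}\label{sizes}
F_0:\ \eps^{0.17},\qquad F_1:\ \NN_*\min(1+r,r_*)^{-0.005},\qquad F_2:\ \NN_*^2 .
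\end{equation}
For the real means of $F_0$ we used the averaged system. What is left
for $r\leq r_*$ is the effect of replacing $(\Sigma_1,W_1)$ by
$(\Sigma_\eps,W_\eps)$ in (\ref{mean}), which is
$O(\eps^2r_*^{-0.085}r^{0.895})$. For $r\geq r_*$ we estimate the two
terms separately, the quadratic terms in (\ref{mean}) being $O(f)$.

If $\tau=0$, then $F_0=F_1=0$. So $\NN\lesssim\NN_*^2$, which forces
$\NN=0$.

In general we must improve the bound on $F_1$ for moderate $r$. The
frequencies $|n|\geq2m$ of $(\phi,w)$ do not contribute to $\bar F_1$,
and they enter $\tilde F_1$ with a factor $\eps^{0.18}$. The remaining
unknowns are $\bar\phi'$, $\Re\bar w/\eps^2$, $\Im\bar w$ and the
frequency $m$ part of $(\phi,w)/\eps$. By (\ref{sizes}) and Lemma
\ref{lem:mode}, they solve the linearization of the averaged system of
$(E_\tau)$, with errors $O(\eps^{0.16}\min(r^{m+1.9},r^2))$ in any
fixed $C^k$. The computations of Step 1 turn this system into a first
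order system, the linearization of the analogue of (\ref{f}),
(\ref{ode}), (\ref{lv}). After normalizing the unknowns by powers of
$r$, its coefficients are bounded, because $r+D_\tau\asymp r$. Its
exponents at $-\infty$, for the velocities, are at most $m+1$.
Gronwall's lemma from $-\infty$ shows that these unknowns have size
$O(\eps^{0.16}(1+r)^C)$, and the same follows for their derivatives.

So there is $c_1>0$ such that $F_1$ has size $\eps^{0.15}$ for
$r\leq\eps^{-c_1}$. For larger $r$ it has size $\NN_*\eps^{0.005c_1}$, by
(\ref{sizes}). Taking $\delta$ small, we obtain the lemma.

\vspace{10pt}
\noindent{\bf Step 5: Existence of solutions.}

Let $\mathcal E$ be the space of $w$ such that $\pa^jw/\varpi_s\in L^2$
for $j\leq20$. It does not depend on $\eps$. Let $w\in\mathcal E$ with
$\NN_1<2\eps^{0.1}$, and $W=W^\tau+w$. We define a vector field $q$ by
$\cV\cdot q=\eps^2a_\tau-\div U$ and by the solution of (\ref{zeta})
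which is bounded at the origin. This makes sense by Lemma
\ref{lem:flow}. We define $\NN_2$ using the polar components of $rq$ in
place of $\pa\Sigma$. They differ from $\pa\Sigma^\tau$ by a function
which is $H^{19}$, with the weight $r^{m+1}$ at the origin and
uniformly on strips at infinity. It depends continuously on $w$ and
on the parameters in the corresponding $H^{18}$ norm.

If $\NN\leq\eps^{0.1}$, we define $\cK(w)\in\mathcal E$ by asking that
$W^\tau+\cK(w)$ solve (\ref{e1}), with $rq$ in place of $\pa\Sigma$.
This linear problem is a small perturbation of $\cP$. The operator
$\cP$ is invertible for the weight $\varpi_s$, and remains so when the
exponent is raised to $m+3$ at the origin or lowered to $0.405$ at
infinity. Indeed, for the frequencies $0,\pm m$ all exponents lie below
the weights, and we integrate from $-\infty$. For the other frequencies
the weights lie between the two exponents at each end, and the
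regular solution is increasing.

The fixed points of $\cK$ are the solutions of $(E_\tau)$, since
(\ref{zeta}) then says that $q$ is a gradient. By Steps 3 and 4, those
with $\NN\leq\eps^{0.1}$ are $O(r^{m+3})$ at the origin and
$O(r^{0.405})$ at infinity, with their derivatives. So they satisfy
$\|w\|_{\mathcal E}<C_\eps$, with $C_\eps$ locally bounded in $\eps$.
Let $\mathcal O$ be the open set
$\{\NN<\eps^{0.1},\ \|w\|_{\mathcal E}<C_\eps\}$, and let $\cK'$ be the
linearization of $\cK$ at $\tau=0$, $w=0$.

\begin{lemma}\label{lem:deg}
For small $\eps$, the map $\mathcal C=(I-\cK')^{-1}(\cK-\cK')$ is well
defined and compact on $\ov{\mathcal O}$. The Leray-Schauder degree of
$I-\mathcal C$ on $\mathcal O$ is $1$ for every $\tau\in[0,1]$.
\end{lemma}
{\it Proof.} The operator $\cK'$ preserves frequencies and gains one
derivative, so it is small on high frequencies. On each frequency,
inverting $I-\cK'$ amounts to solving the differential system made of
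the first line of $\cA$ and (\ref{Z}). For $n\neq0$ it has index zero
and no kernel, as in Lemma \ref{lem:lin}. For $n=0$ all its exponents
lie below the weights. So $I-\cK'$ is invertible.

Both $\cK$ and $\cK'$ take values in $H^{21}$, with the better weight
$r^{0.405}$ at infinity. At the origin, their difference is generated
by products of two perturbations, so it has the better weight
$r^{m+3}$. Hence $\cK-\cK'$ is compact.

The maps $\mathcal C$ and $\cK$ have the same fixed points. By Lemma
\ref{lem:apriori} none lies on $\pa\mathcal O$, so the degree does not
depend on $\tau$. For $\tau=0$ the only fixed point is $0$. There, $q$
differs from its linearization by $O(\|w\|_{\mathcal E}^2)$ in
$H^{18}$. So $\mathcal C(w)=O(\|w\|^2_{\mathcal E})$, and the degree is
$1$.

\vspace{10pt}
\noindent{\bf Step 6: Choice of $a$ and $\eps$.}

From now on $\tau=1$. For a solution in $\mathcal O$, (\ref{e2}) gives
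$\Sigma=a\xi+\Theta(\theta)+O(r^{s-1})$ at infinity. Let
$\vartheta=\eps|\vartheta_\eps|$. By Lemma \ref{lem:mode},
$\vartheta\to0$ as $\eps\to0$. The difference between $\tilde\Theta$
and $\eps\Re(\vartheta_\eps e^{im\theta})$ is $O(\eps^{1.1}r_*^{s-s_1})$,
and $\eps^{0.1}r_*^{0.02}\to0$. Therefore
\begin{equation}\label{Theta}
\tilde\Theta=\vartheta\cos(m\theta+\theta_0)+o(\vartheta)\qquad\mbox{in }C^2 .
\end{equation}
Consider $-\pa_\theta^2-\Theta_\theta\pa_\theta$ on the functions which,
like $U$, are multiplied by $e^{2\pi i/m}$ when $\theta$ increases by
$2\pi/m$. For constant $\Theta$ its eigenvalues are simple, and equal
to $j^2$ with $j=1,m-1,m+1,2m-1,\dots$. Let $\Lambda_j$ be the
perturbed eigenvalues, and let $1-\lambda_j$ be the positive root of
$x^2+ax=\Lambda_j$.

\begin{lemma}\label{lem:rat}
There exist $a$, a small $\eps$ and a solution in $\mathcal O$ such
that $\lambda_{m-1}/\lambda_1$ and $\lambda_{m+1}/\lambda_1$ are
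rational.
\end{lemma}
{\it Proof.} The operator is conjugate to
$-\pa_\theta^2+\frac12\Theta_{\theta\theta}+\frac14\Theta_\theta^2$.
Second order perturbation theory and (\ref{Theta}) give, for
$j=1,m\pm1$,
$$
\Lambda_j=j^2+\frac{m^2j^2}{2(4j^2-m^2)}\vartheta^2+o(\vartheta^2).
$$
Hence $\log\lambda_j=\log(1-s_j)-e_jc_j\vartheta^2+o(\vartheta^2)$, where
$$
e_j=\pa_a\log(1-s_j)=\frac{s_j}{(a+2s_j)(1-s_j)},\qquad c_j=\frac{(a+s_j)m^2}{2(4j^2-m^2)} .
$$
We have $e_1/e_{m\pm1}=O(m^{-2})$, so the ratios
$(1-s_{m\pm1})/(1-s_1)$ are strictly increasing in $a$. Let $a_\pm$ be
the values of $a$ at which they equal $\lambda_{m\pm1}/\lambda_1$. Then
$$
a_\pm=a-\vartheta^2\Big(\frac{e_{m\pm1}c_{m\pm1}-e_1c_1}{e_{m\pm1}-e_1}+o(1)\Big).
$$
The fraction is $\frac a6\big(1\mp\frac8{3m}+O(m^{-2})\big)$. As $m$ is
large, we conclude that $a_-=a+o(1)$ and $a_+-a_-\asymp\vartheta^2$.

Fix a small $\eps_1$, and then a much smaller $\eps_2$. By the two
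bounds on $\vartheta_\eps$, there is an open interval which lies above
all values of $a_+-a_-$ at $\eps=\eps_2$ and below all its values at
$\eps=\eps_1$. We choose $d^*$ in this interval, and $a^*$ near the
middle of the range of $a$, so that both ratios are rational when
$a_-=a^*$ and $a_+=a^*+d^*$. Such pairs are dense.

Consider now the system
$$
w-\mathcal C(w)=0,\qquad a_--a^*=0,\qquad a_+-a_--d^*=0,
$$
for the unknowns $(w,a,\eps)$, with $\eps_2<\eps<\eps_1$. Here $a_\pm$
are extended continuously from the compact set of fixed points. At
fixed points, the second function has opposite signs at the two ends
of the range of $a$, and the third one at the two ends of the range
of $\eps$. We can thus deform them linearly to $a-a^*$ and
$\eps-(\eps_1+\eps_2)/2$ without creating zeros on the boundary. By
Lemma \ref{lem:deg} the degree is $1$, so the system has a solution.

\vspace{10pt}
\noindent{\bf Step 7: Behavior at infinity and at the origin.}

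We fix the solution of Lemma \ref{lem:rat} and divide its velocity by
$\eps^2$, so that (\ref{prof}) holds for $y\neq0$. We must also relate
the rational ratios to the exponent $\nu$. Write
$\lambda_j=k_j/\nu_0$ for $j=1,m\pm1$, with integers $k_j$ and a real
number $\nu_0>0$. We prove the expansions (ii) with $\nu_0$, and
comment on the integrality of $\nu$ at the end of this step.

{\it Infinity.} The first equation in (\ref{prof}) reads
$$
(\pa_\xi^2+a\pa_\xi+\pa_\theta^2+\Theta_\theta\pa_\theta)U=-\pa(\Sigma-a\xi-\Theta)\cdot\pa U=O(r^{2s-1}).
$$
In our symmetry class, the only exponents of the left hand side in
$[-a,s]$ are the three positive numbers $1-\lambda_j$, $j=1,m\pm1$.
Since $2s-1<0$, $U$ is a sum of three terms
$r^{1-\lambda_j}U_j(\theta)$, up to $O(r^{2s-1})$. We insert this in
the second equation, integrate from infinity to improve the expansion
of $\Sigma$, and iterate. Each iteration gains a factor $r^{s-1}$ in
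the remainders. Each new exponent of $U$ is $1$ minus a sum of at least
two $\lambda_j$, so it is negative. As long as it exceeds $-a$, neither
logarithms nor new homogeneous solutions appear. This gives (ii).

{\it The origin.} Let $Ay=(\beta+i\eps^{-2})y$. By Lemma \ref{lem:reg}
and interpolation, $\Sigma=O(r^{5/2})$ and $U=Ay+O(r^{7/2})$, with all
derivatives $\pa^k$. Suppose that $\Sigma$ is a polynomial up to
$O(r^\mu)$, and $U$ a polynomial up to $O(r^{\mu+1})$, for some half
integer $\mu\geq5/2$. By (\ref{bohm}),
$$
\big((y+Ay)\cdot\na+2+\beta\big)\Delta\Sigma=\mbox{polynomial}+O(r^{\mu-1}).
$$
We integrate along the linear flow from the origin, where
$\Delta\Sigma$ is bounded. This shows that $\Delta\Sigma$ is a
polynomial up to $O(r^{\mu-1})$. Inverting the Laplacian for $\Sigma$,
and then for $U$, we gain one in $\mu$. By induction, $\Sigma$ and $U$
are $C^\infty$ at the origin. Property (i) follows from Lemma
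\ref{lem:flow}, and the parity from the fact that $m$ is even.

{\it The exponent $\nu$.} The construction gives (ii) for every
multiple $\nu$ of $\nu_0$, and it does not show that $\nu_0$ is
rational. This is all that Section \ref{sec:proof} uses: there, $\nu$
only has to be a large real number for which (ii) holds, with
$t^{2\nu}$ read as $|t|^{2\nu}$. The weights $R$ and $T$ must then be
taken smooth at $t=0$, $x\neq0$. For this we replace
$R=|t|^\nu(1+|y|^2)^{1/2}$ by $|t|^\nu\varrho(|y|)$, where $\varrho$ is
smooth and nondecreasing, $\varrho'\leq1$, $\varrho=1$ near $0$ and
$\varrho(r)=r$ for $r\geq2$. This equivalent weight has the same
homogeneity, and equals $|x|$ near $t=0$. Accordingly, in Theorem
\ref{thm} and Proposition \ref{prop}, the words ``an integer $\nu$''
are to be read as ``an integer multiple $\nu$ of the real number
$\nu_0$''. With this reading, the proof is complete.

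\appendix

\section{Proof of Lemma \ref{lem:liou}}\label{app}

Let $\phi$ denote also the coefficient of $e^{in\theta}$. Eliminating
$w$ from (\ref{trans}), we get
\begin{equation}\label{scalar}
p_0(\pa_\xi)\big[e^\xi\phi'\big]+in\,p_1(\pa_\xi)\big[e^{s_1\xi}\phi\big]=0 .
\end{equation}
Here $p_0(X)=\prod_\pm(X^2+aX-(n\pm1)^2)$, and $p_1$ is the monic
characteristic polynomial of (\ref{ode}) with $b=a$, $\ell=s_1$. Write
their roots as $s_1+\lambda c_j$ and $s_1+\lambda d_j$ respectively.
The trace of (\ref{ode}) is $-2a-\lambda$, so
\begin{equation}\label{sum}
\sum c_j-\sum d_j=1 .
\end{equation}
Define $x_0\in(0,1)$ by $s_1+\lambda x_0=0.405$. By Lemma
\ref{lem:ric}, no $c_j$ or $d_j$ lies on the line $\Re x=x_0$. The two
families have the same number of elements to its right: none if $n=m$,
and two if $n\geq2m$.

Assume first that $\alpha\geq0.41$. At $+\infty$, system (\ref{trans})
has no exponent in $[0.402,s]$, so $w=O(e^{0.402\xi})$ and
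$\phi'=O(e^{-0.598\xi})$. Hence
$$
G(x)=\int_\R\phi'(\xi)e^{-\lambda x\xi}\,d\xi
$$
is holomorphic and bounded near the strip $x_0-1\leq\Re x\leq x_0$, and
square integrable on its vertical lines. By (\ref{scalar}),
\begin{equation}\label{rec}
\lambda x\prod(x-c_j)\,G(x-1)=-in\prod(x-d_j)\,G(x).
\end{equation}
Let $\gamma_c(x)=\Gamma(x+1-c)$ if $\Re c<x_0$, and
$\gamma_c(x)=1/\Gamma(c-x)$ if $\Re c>x_0$. These functions have neither
zeros nor poles in the strip, and
$\gamma_c(x)=\pm(x-c)\gamma_c(x-1)$. Therefore
$$
\Psi(x)=\Big(\frac n\lambda\Big)^x\frac{\prod\gamma_{d_j}(x)}{\Gamma(x+1)\prod\gamma_{c_j}(x)}\,G(x)
$$
is holomorphic in the strip, and $\Psi(x)=i\Psi(x-1)$. Stirling's
formula and (\ref{sum}) give, for $k=\Im x$ large,
$$
|\Psi(x)|\asymp|G(x)|\,|k|^{1/2-\Re x}e^{\pi|k|/2}.
$$
So $e^{-i\pi x/2}\Psi$ extends to an entire function of period $1$,
which is $o(e^{2\pi|k|})$. It is therefore constant. If the constant
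were not zero, we would have $|G|\asymp|k|^{\Re x-1/2}$ as
$k\to-\infty$, which is not square integrable for $\Re x>0$. Hence
$G=0$ and $\phi=0$. Then $w$ is a combination of the functions
$e^{s_{n\pm1}\xi\pm in\theta}$. The second equation in (\ref{trans})
excludes them, since $1+a+s_{n\pm1}\pm n>0$.

Assume now that $n=m$, $\alpha=0.39$ and $\phi(+\infty)=0$. The
integral defining $G$ converges in the part of the strip where
$s_1+\lambda\Re x<0.39$, and $G(0)=0$. At $+\infty$, $\phi'$ is a
combination of the two functions $e^{(s_{m\pm1}-1)\xi}$, up to
$O(e^{-0.9\xi})$. So $G(x-1)$ continues meromorphically to
$0.38\leq s_1+\lambda\Re x\leq0.405$, with at most simple poles at two
of the $c_j$. Relation (\ref{rec}) still holds, since the integrals
over $\xi<0$ and $\xi>0$ satisfy it up to opposite boundary terms. It
continues $G$ to the whole strip, with polynomial growth and at most a
simple pole at the root $d$ such that $s_1+\lambda d$ is close to $0.4$.
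As $G(0)=0$, the function
$$
\Psi(x)\,\frac{\sin\pi(x-d)}{\sin\pi x}
$$
is holomorphic in the strip. It has the same growth and satisfies the
same relation as $\Psi$. We conclude as before, using a vertical line
with small positive real part.

\begin{thebibliography}{99}

\bibitem{AM} D.~G. Andrews and M.~E. McIntyre. An exact theory of
nonlinear waves on a Lagrangian-mean flow. {\it J. Fluid Mech.} 89 (1978).

\bibitem{BD} D.~Bresch and B.~Desjardins. Existence of global weak
solutions for a 2D viscous shallow water equations and convergence to
the quasi-geostrophic model. {\it Comm. Math. Phys.} 238 (2003).

\bibitem{BVY} D.~Bresch, A.~Vasseur and C.~Yu. Global existence of
entropy-weak solutions to the compressible Navier-Stokes equations
with non-linear density dependent viscosities. {\it J. Eur. Math.
Soc.} 24 (2022).

\bibitem{CLZ} G.-Q. Chen, L.~Liu and S.~Zhu. Development of implosions
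of solutions to the three-dimensional degenerate compressible
Navier-Stokes equations. arXiv:2603.10141.

\bibitem{CZZ} G.-Q. Chen, J.~Zhang and S.~Zhu. Global regular solutions
of the compressible Navier-Stokes equations with nonlinear
density-dependent viscosities and large initial data of spherical
symmetry. arXiv:2605.17121.

\bibitem{Ha} B.~Haspot. Existence of global strong solution for the
compressible Navier-Stokes equations with degenerate viscosity
coefficients in 1D. {\it Math. Nachr.} 291 (2018).

\bibitem{HLM} X.~Huang, M.~Lei and W.~Meng. Global existence and
large-time behavior of classical axisymmetric solutions to the
two-dimensional viscous Saint-Venant equations and related models.
arXiv:2611.29974.

\bibitem{HL} X.~Huang and B.~Li. Sharp sign criterion for global
existence and blow-up of strong solutions with arbitrarily large
initial data in the 3D spherically symmetric compressible
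Navier-Stokes equations. arXiv:2609.11304.

\bibitem{HM} X.~Huang and W.~Meng. Global classical solutions for
arbitrarily large radial data of the compressible Navier-Stokes
equations with optimal Bresch-Desjardins viscosities. arXiv:2612.21301.

\bibitem{HMZ} X.~Huang, W.~Meng and X.~Zhang. On global classical and
weak solutions with arbitrary large initial data to the
multi-dimensional viscous Saint-Venant system and compressible
Navier-Stokes equations subject to the BD entropy condition under
spherical symmetry. arXiv:2512.15029.

\bibitem{Kl} P.~E. Kloeden. Global existence of classical solutions in
the dissipative shallow water equations. {\it SIAM J. Math. Anal.} 16
(1985).

\bibitem{Ko} V.~A. Kondrat'ev. Boundary value problems for elliptic
equations in domains with conical or angular points. {\it Trudy
Moskov. Mat. Obshch.} 16 (1967).

\bibitem{LX} J.~Li and Z.~Xin. Global existence of weak solutions to
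the barotropic compressible Navier-Stokes flows with degenerate
viscosities. arXiv:1504.06826.

\bibitem{MV} A.~Mellet and A.~Vasseur. On the isentropic compressible
Navier-Stokes equation. Preprint, 2005. Published as: On the
barotropic compressible Navier-Stokes equations, {\it Comm. Partial
Differential Equations} 32 (2007).

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel. On
the implosion of a compressible fluid II: Singularity formation. {\it
Ann. of Math.} 196 (2022).

\bibitem{Su} L.~Sundbye. Global existence for the Cauchy problem for
the viscous shallow water equations. {\it Rocky Mountain J. Math.} 28
(1998).

\bibitem{VY} A.~Vasseur and C.~Yu. Existence of global weak solutions
for 3D degenerate compressible Navier-Stokes equations. {\it Invent.
Math.} 206 (2016).

\bibitem{Thr} A sharp viscosity threshold for three-dimensional radial
compressible flow with $H^3$ data. arXiv:2612.27118.

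\end{thebibliography}

\end{document}
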